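\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Slopes of Hilbert modular forms]{Ghost polynomials and the distribution
of slopes of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fp$ be a prime of norm $q\ge4$ in a totally real field, possibly inert or
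ramified. We prove Gouv\^ea's distribution law for the Hilbert cusp forms that
come from a definite quaternion algebra (all of them, in even degree): when one
weight above $\fp$ tends to infinity, the normalized slopes of $T_{\fp}$
equidistribute on $[0,1/(q+1)]$. The proof compares the minors of $U_{\fp}$
with the ghost polynomials of Bergdall and Pollack.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field, $\fp$ a prime of $F$ above $p$, $q$ its norm,
and $L=F_{\fp}$. Identify $\mathbb{C}$ with $C=\mathbb{C}_p$, and let $\sigma$
be a real embedding of $F$ which then induces $\fp$, so that $L\subset C$. Let
$v$ be the valuation of $C$ for which a uniformizer $\pi$ of $L$ has
$v(\pi)=1$.

When $F=\Q$, Gouv\^ea \cite{Go} conjectured that the valuations of the
eigenvalues of $T_p$ on cusp forms of a fixed level prime to $p$, divided by
the weight, become equidistributed on $[0,1/(p+1)]$ as the weight grows. We
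consider the same question over $F$.

Let $\mathfrak{n}$ and $\mathfrak{d}$ be coprime ideals, both prime to $\fp$,
where $\mathfrak{d}$ is square-free and its number of prime factors has the
parity of $[F:\Q]$. In even degree we may take $\mathfrak{d}=1$. Let $S_k$ be
the space of $\mathfrak{d}$-new Hilbert cusp forms of level
$U_0(\mathfrak{nd})$, or $U_1(\mathfrak{n})\cap U_0(\mathfrak{d})$, of weight
$k+2$ at $\sigma$ and of fixed weights $\ge2$ at the other embeddings. The
\emph{slope} of an eigenform is $k/2+v(a_{\fp})$, where $a_{\fp}$ is the sum of
its Satake parameters at $\fp$, normalized so that the central character has
finite order. Up to an additive constant, this is the valuation of the
eigenvalue of the usual integral operator $T_{\fp}$. Slopes are counted with
multiplicity.

\begin{thm}\label{Main}
Assume $q\ge4$, and let $k\to\infty$ through values for which $S_k\neq0$.
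Uniformly for $0\le x\le1/(q+1)$, the proportion of the slopes on $S_k$ which
are $\le xk$ is
\[
(q+1)x+O\left(\sqrt{(\log k)/k}\right).
\]
\end{thm}

We add several comments.

\medskip

(i) There is no hypothesis on the ramification of $\fp$, or on residual Galois
representations. The theorem implies that only $O(\sqrt{k\log k})$ slopes
exceed $k/(q+1)$, and that every eigenvalue of $T_{\fp}$, zero included, has
multiplicity $O(\sqrt{k\log k})$.

(ii) Bergdall and Pollack \cite{BP1,BP2} showed that Gouv\^ea's law follows
from their ghost conjecture. Liu, Truong, Xiao and Zhao \cite{LTXZ} proved that
conjecture for $p\ge11$ and residual representations which are reducible and
very generic at $p$; see Wang \cite{Wa} for a non-generic extension. These
works concern $GL_2(\Q_p)$, and \cite{LTXZ} uses the $p$-adic Langlands
correspondence for that group. For Hilbert forms, Birkbeck \cite{Bi} gave
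computations and a lower bound for the Newton polygon. Johansson and Newton
\cite{JN} let one weight vary, as we do, but near the boundary of weight space
and for $p$ totally split. We know of no earlier case of Gouv\^ea's law with
$L\neq\Q_p$.

(iii) Theorem \ref{Main} comes from a local statement, Theorem \ref{Local},
which holds for every cocompact discrete subgroup of $PGL_2(L)$.

(iv) The method also applies to overconvergent forms of a fixed weight (Theorem
\ref{Fixed}). It gives the asymptotics of the slopes, and shows that every form
in the image of a certain power of $U_{\fp}$ is a limit of its finite slope
projections. This is a version, for $GL_2(L)$, of the spectral expansions
proposed by Gouv\^ea and Mazur \cite{GM} and obtained by Loeffler \cite{Lo} for
$2$-adic modular functions of level one.

(v) We leave open the primes of norm $2$ and $3$ (see Lemma \ref{good}), the
forms in odd degree which transfer to no definite quaternion algebra, and the
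simultaneous growth of several weights.

\medskip

It is easy to show that there are not too many small slopes. The difficulty is
to produce them, that is, to show that enough coefficients $c_N$ of
$\det(1-XU_{\fp})$ suffer no unexpected cancellation. We let the weight move in
a small disc, with a parameter $s$ vanishing at the weight $k$. The minors
which make up $c_N(s)$ have forced zeros at classical weights, and are nearly
divisible by an explicit ghost polynomial $g_N(s)$. For $N$ close to the
dimension of a classical space with nebentypus, of weight $s^*$, the
Atkin--Lehner involution bounds $|c_N(s^*)|$ from below. An identity between
valuations shows that this almost matches our upper bound for $|c_N/g_N|$. If
$s^*$ is $p$-adically close enough to $0$, and the poles of $c_N/g_N$ that
matter are far from it, the lower bound passes from $s^*$ to $0$. We keep those
poles away by choosing the nebentypus.

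\medskip

Three ideas are taken from earlier work on $GL_2(\Q_p)$. The polynomials $g_N$
are those of \cite{BP1}. The corank bound of Lemma \ref{zeros} is modelled on
\cite{LTXZ}. Proving that an estimate on minors is sharp by means of
Atkin--Lehner theory is the method of Liu, Wan and Xiao \cite{LWX}, and Lemma
\ref{gauss} is a substitute for their estimate. For $L=\Q_p$ their method gives
an exact equality. Our estimates carry error terms, and the passage from $s^*$
to $0$ is what absorbs them.

\section{Forms on the tree}

\subsection{Definition}

Let $\OO$ be the ring of integers of $L$, $e=v(p)$, $G=GL_2(L)$ and
$K=GL_2(\OO)$. The vertices of the Bruhat--Tits tree are the cosets $g\xi_0$,
where $\xi_0=KL^{\times}$. Let $P_k$ be the space of polynomials of degree
$\le k$ over $C$, with the right action
\[
(f|_kg)(x)=(cx+d)^kf\left(\frac{ax+b}{cx+d}\right),\qquad g=\mat abcd.
\]

Let $\Gamma\subset PGL_2(L)$ be discrete and cocompact, and
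$\widetilde{\Gamma}$ its preimage in $SL_2(C)$. Let $W\neq0$ be a finite
dimensional representation of $\widetilde{\Gamma}$ over $C$, on which $-1$ acts
by $(-1)^k$. Then $\Gamma$ acts on $P_k\otimes W$, by $f\mapsto
f|_k\gamma^{-1}$ on the first factor. Let $S_k(\Gamma,W)$ be the space of
$\Gamma$-equivariant maps $\Phi$ from the vertices to $P_k\otimes W$. Fix
$\pi^{1/2}$ and put
\[
T\Phi(\xi)=\pi^{k/2}\sum_{\xi'\sim\xi}\Phi(\xi'),\qquad
t=\dim W\sum_{\xi\bmod\Gamma}|\Gamma_{\xi}|^{-1},\qquad\rho=(q+1)t.
\]
The slopes of an operator are the valuations of its eigenvalues. Implied
constants may depend on $L$, $\Gamma$ and $W$, but not on $k$.

\begin{thm}\label{Local}
Assume $q\ge4$ and $k\ge2$. For $0\le h\le k/(q+1)$, the number of slopes
$\le h$ of $T$ on $S_k(\Gamma,W)$ is $\rho h+O(\sqrt{k\log k})$. Moreover,
$\dim S_k(\Gamma,W)\le tk+O(1)$.
\end{thm}

\subsection{Quaternion algebras}

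We deduce Theorem \ref{Main} from Theorem \ref{Local}. Let $D$ be the totally
definite quaternion algebra over $F$ of discriminant $\mathfrak{d}$. For $k>0$
the Jacquet--Langlands correspondence \cite{JL} identifies $S_k$ with the space
of $D^{\times}$-equivariant maps
\[
(D\otimes\mathbb{A}_f)^{\times}/KK^{\fp}\rightarrow
\bigotimes_{\tau}\mathrm{Sym}^{k_{\tau}-2}.
\]
Here $K^{\fp}$ is the level away from $\fp$, the $k_{\tau}$ are the weights,
and $\gamma$ acts on the factor $\tau$ through
$\tau(\gamma)/\sqrt{\tau(\mathrm{Nrd}\,\gamma)}\in SU(2)$. The operator
$K\mat{\pi}001K$ has the eigenvalues $\sqrt{q}\,a_{\fp}$.

This space is a finite sum of spaces of $\Delta$-equivariant maps on $G/K$, for
subgroups $\Delta\subset D^{\times}$ whose images $\Gamma$ in $PGL_2(L)$ are
discrete and cocompact. The central element $\pi\in G$ acts with bounded finite
order. On its $\zeta^2$-eigenspace, multiplication by $\zeta^{-v(\det g)}$
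produces equivariant maps on the vertices. Their values lie in $P_k\otimes W$,
where $P_k$ is the factor at $\sigma$, and $W$ is the product of the other
factors, twisted by $\zeta^{-v\circ\det}$. The kernel of $\Delta\to\Gamma$ acts
on $P_k\otimes W$ by scalars. If it acts non-trivially, the summand vanishes.
Otherwise $W$ becomes a representation of $\widetilde{\Gamma}$, depending only
on the parity of $k$, and the summand is $S_k(\Gamma,W)$. The slopes of $T$ on
it are $k/2+v(a_{\fp})+v(q)/2$. Theorem \ref{Main} follows by adding the
finitely many summands.

\section{The upper bound}

For an operator $U$, on a finite dimensional space or compact, write
$\det(1-XU)=\sum c_NX^N$. Recall from \cite{Se} that $(-1)^Nc_N$ is the sum of
the principal $N\times N$ minors of $U$ in an orthonormal basis. If the $h_i$
are the finite slopes and $x_+=\max\{x,0\}$, the theory of the Newton polygon
gives
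\begin{equation}\label{Sigma}
\Sigma_U(h):=\sum_i(h-h_i)_+=\max_N\,(Nh-v(c_N)).
\end{equation}

\begin{prop}\label{upper}
We have $\dim S_k(\Gamma,W)\le tk+O(1)$, and
$\Sigma_T(h)\le\rho h^2/2+O(h+1)$ for all $h\ge0$.
\end{prop}

\begin{proof}
View the elements of $P_k$ as binary forms, with zeros in $\mathbb{P}^1(C)$.
Let $z$ be a point with trivial stabilizer in $\Gamma_{\xi}$. If $\Phi(\xi)$
vanishes at $z$ to order $\lceil(k+1)/|\Gamma_{\xi}|\rceil$, then it does so on
the whole orbit $\Gamma_{\xi}z$, and is zero. This bounds the dimension.

For $\xi=g\xi_0$ put $\|f\|_{\xi}=|\det g|^{-k/2}\|f|_kg\|$, where $\|\cdot\|$
is the Gauss norm. Since the stabilizers are finite, we can choose an
equivariant family of $\OO_C$-lattices $W_{\xi}\subset W$. We obtain
equivariant norms $\|\cdot\|_{\xi}$ on $P_k\otimes W$, and the norm
$\max_{\xi}\|\Phi(\xi)\|_{\xi}$ on $S_k(\Gamma,W)$.

Write a directed edge as $\be=(\xi,\xi')=(g\xi_0,g\mat{\pi}001\xi_0)$. The disc
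$D_{\be}=g\cdot\{|x|\le|\pi|\}$ depends only on $\be$. If $f\neq0$ has $n$
zeros in $D_{\be}$ and $f_0=f|_kg$, then
\[
\|\pi^{k/2}f\|_{\xi'}/\|f\|_{\xi}=\|f_0(\pi x)\|/\|f_0\|\le|\pi|^n.
\]
For one $\be$ in each $\Gamma$-orbit choose $z_{\be}\in D_{\be}$ with trivial
stabilizer in $\Gamma_{\be}$. Let $S^{(n)}$ consist of the $\Phi$ such that,
for each of these edges, $\Phi(\xi)$ vanishes at $z_{\be}$ to order
$\lceil n/|\Gamma_{\be}|\rceil$. Its codimension is at most $\rho n+O(1)$, and
the norm of $T$ on it is $O(|\pi|^n)$. In an orthonormal basis adapted to the
filtration $S^{(n)}$, the $i$th column of $T$ therefore has valuation
$\ge i/\rho-O(1)$. Hence $v(c_N)\ge N^2/(2\rho)-O(N)$, and we apply
(\ref{Sigma}).
\end{proof}

\section{Overconvergent forms and the lower bound}

\subsection{Reduction to free groups}

It is enough to prove that
\begin{equation}\label{goal}
\Sigma_T(h)\ge\rho h^2/2-O(k\log k)\qquad(0\le h\le k/(q+1)).
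\end{equation}
Indeed, let $\eta=\sqrt{k\log k}$. The number of slopes $\le h$ lies between
$(\Sigma_T(h)-\Sigma_T(h-\eta))/\eta$ and
$(\Sigma_T(h+\eta)-\Sigma_T(h))/\eta$. By (\ref{goal}) and Proposition
\ref{upper} it is $\rho h+O(\eta)$, the lower bound being trivial if $h<\eta$.

Let $\Gamma'\subset\Gamma$ be torsion-free of finite index. Then
\[
S_k(\Gamma',W)\simeq S_k(\Gamma,W\otimes C[\Gamma/\Gamma'])
=S_k(\Gamma,W)\oplus S_k(\Gamma,W')
\]
for some $W'$, and both $\Sigma_T$ and $\rho$ are additive. Thus (\ref{goal})
for $\Gamma'$, and Proposition \ref{upper} for $W'$, give (\ref{goal}) for
$(\Gamma,W)$.

Assume henceforth that $\Gamma$ is torsion-free. It acts on the tree freely and
without inversions, so it is a free group. Lift it to $G$, choose a square root
of the character $\det$ of $\Gamma$, and let $\gamma\in\Gamma$ act on $W$ as
\[
\left(\pi^{-v(\det\gamma)/2}\sqrt{\det\gamma}\right)^k\cdot
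\left(\gamma/\sqrt{\det\gamma}\right).
\]
The first factor is a character with values in $\OO_C^{\times}$. Twisting $W$
by such a character preserves the lattices $W_{\xi}$, and \emph{none of the
implied constants below is affected by it}. The formula
$\phi(g)=\pi^{-kv(\det g)/2}\Phi(g\xi_0)|_kg$ identifies $S_k(\Gamma,W)$ with
the space of maps $\phi:G\to P_k\otimes W$ such that
\begin{equation}\label{form}
\phi(\gamma gu\pi^m)=\gamma\phi(g)|_ku\qquad(\gamma\in\Gamma,\ u\in K,\ m\in\Z),
\end{equation}
where $\gamma$ now acts on $W$ alone. In this model
$T\phi(g)=\sum\phi(g\alpha^{-1})|_k\alpha$, summed over
$K\backslash K\mat{\pi}001K$.

\subsection{The operator $U$}

We follow the definitions of \cite{Bu}. Write $x=\omega(x)\langle x\rangle$ for
$x\in\OO^{\times}$, where $\omega$ is the Teichm\"uller character. A
\emph{weight} is a character $\kappa=\omega^j\langle\cdot\rangle^z$ with
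$z\in\Z_p$. Integral matrices with $\pi\mid c$ and $d\in\OO^{\times}$ act on
the Tate algebra $C\langle x\rangle$ by
\[
(f|_{\kappa}g)(x)=\kappa(d)(1+cx/d)^zf\left(\frac{ax+b}{cx+d}\right).
\]
Let $B\subset K$ be the Iwahori subgroup defined by $\pi\mid c$. Let
$\M_{\kappa}$ be the Banach space of maps $G\to C\langle x\rangle\otimes W$
which satisfy (\ref{form}) with $B$ and $\kappa$ in place of $K$ and $k$. Put
\[
\Pi=\mat01{\pi}0,\qquad\beta_c=\mat011c,\qquad
\alpha_c=\beta_c\Pi=\mat{\pi}0{\pi c}1,
\]
\[
U\phi(g)=\sum_{c\in\OO/\pi}\phi(g\alpha_c^{-1})|_{\kappa}\alpha_c.
\]

The cosets $gB\pi^{\Z}$ are the directed edges $(g\xi_0,g\Pi\xi_0)$. Choose
representatives $g_{\be}$ for their $\Gamma$-orbits, so that the opposite edge
has $g_{\bar{\be}}\in g_{\be}\Pi\pi^{\Z}$. For each pair $\be,\bar{\be}$ choose
one basis of $W$ which is orthogonal for the lattices at both endpoints. A
\emph{label} is a pair $(\be,\mathbf{w})$ with $\mathbf{w}$ in this basis;
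there are $\rho$ labels. An \emph{index} is a triple $\ba=(\be,\mathbf{w},i)$
with $i\ge0$, and $\deg\ba=i$. The coefficients of $x^i\otimes\mathbf{w}$ in
the $\phi(g_{\be})$ are orthonormal coordinates on $\M_{\kappa}$. For a finite
set $I$ of indices, $U[I]$ is the corresponding principal submatrix.

Writing $g_{\be}\alpha_c^{-1}=\gamma g_{\be'}u\pi^m$, we see that
$U\phi(g_{\be})$ is a sum of terms
\begin{equation}\label{terms}
\gamma\phi(g_{\be'})|_{\kappa}\alpha,\qquad
\alpha=\mat{\pi a}b{\pi c}d,\quad a,b,c\in\OO,\quad d\in\OO^{\times}.
\end{equation}
Here $\gamma$ maps the lattice at the origin of $\be'$ onto the lattice at the
end of $\be$. Let $v_0(\be,\mathbf{w})$ and $v_1(\be,\mathbf{w})$ be the
valuations of $\mathbf{w}$ for the lattices at the origin and at the end of
$\be$. The entries of $\gamma$ then have valuation at least
$v_0(\be',\mathbf{w}')-v_1(\be,\mathbf{w})$. Put $\epsilon=v_0-v_1$. Since
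reversing an edge changes the sign of $\epsilon$, \emph{the sum of $\epsilon$
over all labels is zero}. As $x^i|_{\kappa}\alpha\in\OO[[\pi x]]$, the row
$\ba$ of $U$ has valuation $\ge\deg\ba-O(1)$. Thus $U$ is compact, and
\begin{equation}\label{crude}
v(\det U[I])\ge\sum_{\ba\in I}(\deg\ba+\epsilon(\ba)).
\end{equation}

\subsection{Classical weights}

Let $\kappa(x)=x^{\ell}\chi(x)$, with $\ell\ge0$ and $\chi$ a power of
$\omega$. The indices of degree $\le\ell$ span a $U$-stable subspace
$\M_{\kappa}^{cl}$ of dimension $\rho(\ell+1)$. On maps $G\to P_{\ell}\otimes W$
define
\[
(\phi\cdot g_0)(g)=\phi(gg_0^{-1})|_{\ell}g_0,\qquad
w\phi=\phi\cdot\Pi,\qquad J\phi=\sum_c\phi\cdot\beta_c.
\]
On $\M_{\kappa}^{cl}$ we have $U=wJ$ and $w^2=\pi^{\ell}$. The next lemma is
standard.

\begin{lem}\label{classical}
(i) If $\chi=1$, then $w$ permutes the coordinate lines of $\M_{\kappa}^{cl}$
by $(\be,\mathbf{w},i)\mapsto(\bar{\be},\mathbf{w},\ell-i)$, and $U+w$ has rank
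at most $t(\ell+1)$.

(ii) If $\kappa(x)=x^k$ and $k$ is large, the slopes $<k/2$ of $U$ on
$\M_{\kappa}$ are the slopes $<k/2$ of $T$.

(iii) If $\chi\neq1$, the map $h\mapsto\ell+v(q)-h$ carries the slopes on
$\M_{\kappa}^{cl}$ to the slopes on the classical space of weight
$x^{\ell}\chi^{-1}$, formed with a twist of $W$ by an $\OO_C^{\times}$-valued
character.
\end{lem}

\begin{proof}
(i) We have $x^i|_{\ell}\Pi=(\pi x)^{\ell-i}$. The trace $\mathrm{Tr}=1+J$ maps
to the forms of level $K$, a space of dimension $t(\ell+1)$, and
$U+w=w\,\mathrm{Tr}$.

(ii) On forms of level $K$ we have $\mathrm{Tr}=q+1$ and $\mathrm{Tr}\,w=T$.
Using $(1+Xw)^{-1}=(1-Xw)/(1-\pi^kX^2)$, we get Ihara's formula
\[
\det(1-XU|\M_{\kappa}^{cl})
=\det(1+Xw)\det\left(\frac{1-XT+q\pi^kX^2}{1-\pi^kX^2}\right).
\]
The slopes of $w$ equal $k/2$. The polynomial $1-aX+q\pi^kX^2$ has a reciprocal
root of valuation $<k/2$ exactly when $v(a)<k/2$, and then it has just one, of
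valuation $v(a)$. By (\ref{crude}), the slopes on
$\M_{\kappa}/\M_{\kappa}^{cl}$ are $\ge k-O(1)$.

(iii) Through $\phi\mapsto\phi\cdot u$, the group $B$ acts on
$\M_{\kappa}^{cl}$ by $\chi(d)^{-1}$. Let $\M'$ be the analogous space on which
it acts by $\chi(a)^{-1}$. Both $w$ and $J$ exchange the two spaces. For a unit
$c$,
\[
\beta_0\beta_{c'}=\mat1{c'}01,\qquad
\beta_c\beta_{c'}=\mat{-1/c}10c\beta_{c'+1/c}.
\]
As $\chi\neq1$, this gives $J^2=q$. Hence $U'=wJ$ on $\M'$ satisfies
$U'(w^{-1}Uw)=q\pi^{\ell}$. Finally, put $\chi(\pi)=1$. Multiplication by
$\chi(\det g)^{-1}$ identifies $(\M',U')$ with the classical space of weight
$x^{\ell}\chi^{-1}$ for $W\otimes(\chi^{-1}\circ\det)$.
\end{proof}

\subsection{An estimate for the minors}

Fix a power $Q$ of $p$ such that $Q\ge20e$ and $x^{(q-1)Q}\equiv1\bmod p^2$ for
all $x\in\OO^{\times}$. Let $k$ be any integer. For $s\in\Z_p$ let $U(s)$ be
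the operator $U$ in weight
\[
\kappa_s(x)=x^k\langle x\rangle^{(q-1)Qs},
\]
and let $c_N(s)$ be the coefficients of $\det(1-XU(s))$.

For $j\in\Z$ put $\theta(j)=\min\{v(j/Q),v(q)\}$ if $Q\mid j$, and
$\theta(j)=0$ otherwise. This function is even, of period $qQ$, and
$\theta(0)=v(q)$. Let
\[
\lambda(i)=i-v(\lfloor i/Q\rfloor!)+v(\lfloor i/(qQ)\rfloor!)
=i-\sum_{j=1}^i\theta(j).
\]
If $\mu$ is the mean value of $\theta$, then $\lambda(i)=(1-\mu)i+O(1)$. Since
$v(m!)\le em$, we have $\mu\le e/Q$.

Given $n\ge1$, let $I_n$ be the set of the $\rho n$ indices of degree $<n$. We
measure the distance from a finite set $I$ to $I_n$ by its \emph{excess}
\[
\ex(I)=\sum_{\ba\in I\triangle I_n}\delta(\ba),\qquad
\delta(\ba)=\left|\deg\ba-n+\tfrac12\right|.
\]
Each value of $\delta$ is taken at most $2\rho$ times, so
$|I\triangle I_n|=O(\sqrt{\ex(I)})$. If $|I|=|I'|$, then
\begin{equation}\label{excess}
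\sum_{\ba\in I}\deg\ba-\sum_{\ba\in I'}\deg\ba=\ex(I)-\ex(I')\le\ex(I).
\end{equation}
Let $v_G$ be the Gauss valuation of $C\langle s\rangle$.

\begin{lem}\label{gauss}
The entries of $U(s)$ lie in $C\langle s\rangle$, and
\[
v_G(\det U[I])\ge\sum_{\ba\in I}(\lambda(\deg\ba)+\epsilon(\ba))
-\frac eQ\ex(I).
\]
\end{lem}

\begin{proof}
Let $\Theta=x^{qQ}-x^Q$. For $i=qQj+r$ with $0\le r<qQ$, put $f_i=\Theta^jx^r$
and $\beta(i)=v(j!)$. The polynomial $f_i$ is monic of degree $i$.

Let $y=\pi x$, and let $\mathcal{D}$ be the set of series $\sum a_iy^i$ with
$a_i\in C\langle s\rangle$ and $v_G(a_i)\ge-v(\lfloor i/Q\rfloor!)$. It is a
module over $\OO_C\langle s\rangle[[y]]$, and both $y^{Qm}\mathcal{D}$ and
$p^m\mathcal{D}$ lie in $m!\,\mathcal{D}$. By the binomial theorem,
\begin{equation}\label{dp}
(pA_1+y^QA_2)^j\,\mathcal{D}\subset j!\,\mathcal{D}\qquad(A_1,A_2\in\OO[[y]]).
\end{equation}
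Take $\alpha$ as in (\ref{terms}). Its factor of automorphy is
\[
(cy+d)^k\,(d^{(q-1)Q})^s\,(1+cy/d)^{(q-1)Qs}.
\]
The first two factors lie in $\OO\langle s\rangle[[y]]$. The third lies in
$\mathcal{D}$, as one sees by writing $(1+cy/d)^Q=(1+(cy/d)^Q)(1+pyA_3)$, with
$A_3\in\OO[[y]]$, and expanding two binomial series. Next,
$Z=(ay+b)/(cy+d)$ satisfies $Z^{qQ}\equiv Z(0)^{qQ}\equiv Z(0)^Q\equiv Z^Q$
modulo $(p,y^Q)$. So (\ref{dp}) applies to $\Theta(Z)$, and the coefficient of
$x^i$ in $f_{i'}|_{\kappa_s}\alpha$ has
\begin{equation}\label{entry}
v_G\ge i-v(\lfloor i/Q\rfloor!)+\beta(i').
\end{equation}

To return to monomials, write $x^i=\sum_{i'\le i}Y_{i'i}f_{i'}$. We have
\[
x^i=x^r(\Theta+x^Q)^j=\sum_m\binom jm\Theta^{j-m}x^{r+Qm},
\]
and $\Theta^{j-m}x^{r+Qm}$ is an integral combination of the $f_{i'}$ with
$qQ(j-m)\le i'\le i-Qm$. For these $i'$ we have $v((j-m)!)\le\beta(i')$ and
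$v(m!)\le e(i-i')/Q$. Therefore
\begin{equation}\label{Y}
v(Y_{i'i})\ge\beta(i)-\beta(i')-\frac eQ(i-i').
\end{equation}
Now $U=U^{\flat}Y$, where $U^{\flat}$ is the matrix of $U$ from the basis
$(f_i)$ to the basis $(x^i)$, and $Y$ preserves labels. By the Cauchy--Binet
formula, $\det U[I]$ is the finite sum
$\sum_{I'}\det U^{\flat}[I,I']\det Y[I',I]$. Combine (\ref{entry}), (\ref{Y}),
(\ref{excess}) and the bound on the entries of $\gamma$.
\end{proof}

\subsection{The ghost polynomials}

Let $\mathcal{L}$ be the set of $\ell\ge0$ with $\ell\equiv k\bmod(q-1)Q$. The
integer $s_{\ell}=(\ell-k)/((q-1)Q)$ corresponds to the weight $x^{\ell}$. Put
\[
m_N(\ell)=\left(\min\{N-t(\ell+1),\,qt(\ell+1)-N\}\right)_+,\qquad
g_N(s)=\prod_{\ell\in\mathcal{L}}(s-s_{\ell})^{m_N(\ell)}.
\]

\begin{lem}\label{zeros}
If $|I|=N$, then $\det U[I]$ vanishes at $s_{\ell}$ to order at least
\[
m_N(\ell)-2\,\#\{\ba\in I\triangle I_n:\ 2\delta(\ba)\ge|\ell+1-2n|\}.
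\]
\end{lem}

\begin{proof}
The order is at least the corank of $U(s_{\ell})[I]$. Let $N_1$ be the number
of $\ba\in I$ with $\deg\ba\le\ell$ and $w\ba\notin I$. In the rows belonging
to $I$, these columns of $U$ agree with those of $U+w$. By Lemma
\ref{classical}(i) the corank is at least $N_1-t(\ell+1)$.

The degrees of $\ba$ and $w\ba$ add up to $\ell$. Hence
\[
N_1\ge N-2\,\#\{\ba\in I:\ \deg\ba\ge\ell/2\}.
\]
Since $N_1$ also counts the $\ba\notin I$ with $\deg\ba\le\ell$ and
$w\ba\in I$,
\[
N_1\ge\rho(\ell+1)-N-2\,\#\{\ba\notin I:\ \deg\ba\le\ell/2\}.
\]
Use the first inequality if $\ell+1\ge2n$, and the second otherwise.
\end{proof}

For $|I|=N$ consider the meromorphic function
\[
\psi_I=\frac{\det U[I]}{\pi^{H_N}g_N},\qquad
H_N=\rho\sum_{i<n}\lambda(i)+(N-\rho n)\lambda(n).
\]

\begin{cor}\label{psi}
Let $s\in\OO_C$ and $\Lambda\ge1$. Suppose that $v(s-s_{\ell})\le\Lambda$
whenever $m_N(\ell)>0$ and $|\ell+1-2n|\le2\ex(I)$. Then $\psi_I$ is regular at
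$s$, and
\[
v(\psi_I(s))\ge\tfrac12\ex(I)-O\left(\Lambda\sqrt{\ex(I)}\right).
\]
Moreover, $\psi_{I_n}\in\OO_C\langle s\rangle$.
\end{cor}

\begin{proof}
For $\ba\in I\triangle I_n$ let $p_{\ba}$ be the product of the $s-s_{\ell}$
with $m_N(\ell)>0$ and $|\ell+1-2n|\le2\delta(\ba)$. By Lemma \ref{zeros},
$\psi_I\prod p_{\ba}^2$ lies in $C\langle s\rangle$. As $v_G(s-s_{\ell})=0$,
Lemma \ref{gauss} shows that its Gauss valuation is at least
\[
(1-\mu-e/Q)\ex(I)-O(|I\triangle I_n|).
\]
This proves the last assertion. The roots of $p_{\ba}$ are distinct integers in
an interval of length $4\delta(\ba)/Q$. If $s_0$ is the root nearest to $s$,
every other root has $v(s-s_{\ell})\le v(s_0-s_{\ell})$. Hence
\[
v(p_{\ba}(s))\le\Lambda+v(\lfloor4\delta(\ba)/Q\rfloor!)
\le\Lambda+4e\delta(\ba)/Q.
\]
It remains to note that $\mu+9e/Q\le1/2$.
\end{proof}

\subsection{The estimate is sharp at Atkin--Lehner points}

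Suppose that $r=n-1-k$ is divisible by $Q$, but not by $q-1$. Put
\[
s^*=\frac r{(q-1)Q}\in\Z_p,\qquad\text{so that}\qquad
\kappa_{s^*}(x)=x^{n-1}\omega(x)^{-r}.
\]
The classical subspace in this weight is spanned by $I_n$. Let
$d=v(\det U(s^*)[I_n])$.

It is convenient to replace $\ell\in\mathcal{L}$ by $j=\ell+1-n$, which belongs
to
\[
\J=\{j\in Q\Z:\ j\equiv-r\bmod q-1\}.
\]
Then $0\notin\J$ and $v(s^*-s_{\ell})=v(j/Q)$. Multiplication by $q$ maps $\J$
bijectively onto $\J\cap qQ\Z$. Consequently, for every finitely supported
function $\tau$ on the positive integers,
\begin{equation}\label{identity}
\sum_{j\in\J,\,j>0}(\tau(j)-\tau(qj))\,v(j/Q)
=\sum_{j\in\J,\,j>0}\tau(j)\theta(j).
\end{equation}

\begin{lem}\label{sharp}
We have $d=H_{\rho n}+v(g_{\rho n}(s^*))+O(1)$, and $d\le\rho n^2/2+O(n)$.
\end{lem}

\begin{proof}
Let $\tau(j)=(qn-j)_+-(n-j)_+$. Then
\[
m_{\rho n}(\ell)=t\left(\min\{qn-j,\,qj-n\}\right)_+,
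\]
which is $t(\tau(j)-\tau(qj))$ for $j>0$, and vanishes for $j\le0$. By
Corollary \ref{psi} and (\ref{identity}),
\begin{equation}\label{defect}
0\le v(\psi_{I_n}(s^*))=d-H_{\rho n}-t\sum_{j\in\J,\,j>0}\tau(j)\theta(j).
\end{equation}
Replace $k$ by $n-1+r$, and twist $W$ as in Lemma \ref{classical}(iii). We get
the same inequality with $-\J$ in place of $\J$, and with a number $d'$ such
that
\[
d+d'=\rho n(n-1)+\rho nv(q).
\]
By (\ref{crude}), $d'\ge\rho n(n-1)/2$, which gives the second assertion. For
the first, it suffices to show that the two non-negative quantities
(\ref{defect}) have bounded sum.

If $\varphi$ is an even periodic function on $\Z$ with mean $\bar{\varphi}$,
then for integers $m\ge0$
\[
\sum_{j>0}(m-j)_+\varphi(j)=\bar{\varphi}m^2/2-\varphi(0)m/2+O(1).
\]
Indeed, the remainder, extended to an even function of $m$, has second
difference $\varphi-\bar{\varphi}$, so it is periodic. Taking $\varphi=\theta$
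we find
\[
2H_{\rho n}=\rho n(n-1)-\rho\mu n^2+\rho nv(q)+O(1).
\]
Now take $\varphi=\theta\cdot(1_{\J}+1_{-\J})$. It vanishes at $0$, and its
mean is $2\mu/(q-1)$ by the Chinese remainder theorem. Thus
\[
t\sum_{j>0}\tau(j)\varphi(j)=\frac{t\mu}{q-1}(q^2-1)n^2+O(1)=\rho\mu n^2+O(1).
\]
The last two expressions add up to $d+d'+O(1)$.
\end{proof}

\subsection{Choice of the nebentypus}

Let $R\ge|k|$ be large, and let $M$ be an integer with $\sqrt R\le p^M\le R$.
Put $E=(\log R)^3$, and let $\nu=O(\log\log R)$ be the least integer with
$p^{\nu}>4E$. Call $n\in[1,R]$ \emph{good} if
\begin{enumerate}
\item[(a)] $r=n-1-k$ is divisible by $Qp^M$, but not by $q-1$;
\item[(b)] no $j\in\J$ with $|j-n|\le2E$ is divisible by $Qp^{\nu}$.
\end{enumerate}
The assumption $q\ge4$ enters through the following lemma.

\begin{lem}\label{good}
There is a residue class modulo $(q-1)Qp^M$ all of whose members in $[1,R]$ are
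good.
\end{lem}

\begin{proof}
Let $n\equiv k+1\bmod Qp^M$. If $j=n+z$ violates (b), then
$z\equiv-k-1\bmod Qp^{\nu}$. There is at most one such $z$ in $[-2E,2E]$, and
it does not depend on $n$. Furthermore $j\in\J$ requires
$2r\equiv-k-1-z\bmod q-1$. Since $q-1\ge3$, this fails for one of the two
non-zero classes $r\equiv1,2\bmod q-1$.
\end{proof}

\begin{lem}\label{atstar}
Let $n$ be good. There is an $N=\rho n+O(1)$ such that
\[
v(c_N(s^*))\le\rho n^2/2+O(n),\qquad
v(c_N(s^*))\le H_N+v(g_N(s^*))+O(\nu).
\]
\end{lem}

\begin{proof}
Let $N$ be the number of slopes $\le n$ of $U(s^*)$, and $N'=N-\rho n$. By
(\ref{crude}), only $O(1)$ slopes on the quotient by the classical subspace are
$\le n$. By Lemma \ref{classical}(iii), the classical slopes $>n$ correspond to
slopes $<v(q)$ in another weight, and by (\ref{crude}) there are $O(1)$ of
those. So $N'=O(1)$. Since $Nn-v(c_N(s^*))=\Sigma_{U(s^*)}(n)\ge\rho n^2-d$, we
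have
\[
v(c_N(s^*))\le d+N'n.
\]
Lemma \ref{sharp} now gives the first inequality. As
$n-\lambda(n)=\mu n+O(1)$, it reduces the second to
\begin{equation}\label{shift}
v(g_N(s^*))-v(g_{\rho n}(s^*))=N'\mu n+O(\nu).
\end{equation}

Let $\tau$ be the characteristic function of $(n,qn]$. Then
\[
m_N(\ell)-m_{\rho n}(\ell)=N'(\tau(j)-\tau(qj)),
\]
apart from bounded errors at those $j\in\J$ which are within $O(1)$ of $n/q$,
$n$ or $qn$. By (\ref{identity}) the main term contributes $N'\mu n+O(1)$ to
(\ref{shift}). The exceptional $j$ have $v(j/Q)=O(\nu)$. For $j$ near $n$ this
is (b). For $j$ near $n/q$ apply (b) to $qj$. For $j$ near $qn$, either
$qQ\nmid j$, or (b) applies to $j/q$.
\end{proof}

\subsection{From $s^*$ to the weight $k$}

\begin{prop}\label{key}
Let $R$ be large, $n$ good, and $N$ as in Lemma \ref{atstar}. If $g_N(0)\neq0$,
then
\[
v(c_N(0))\le\rho n^2/2+O\left(R\,(1+\log(R/p^M))\right).
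\]
\end{prop}

\begin{proof}
Let $s$ be $0$ or $s^*$. If $m_N(\ell)>0$, then $(q-1)(s-s_{\ell})$ is a
non-zero integer of size $O(R)$. In particular
\[
\psi(s)=\frac{(-1)^Nc_N(s)}{\pi^{H_N}g_N(s)}=\sum_{|I|=N}\psi_I(s)
\]
is defined. Corollary \ref{psi} applies with $\Lambda=O(\log R)$, and shows
that the terms with $\ex(I)>E$ have valuation $\ge E/4$ at both points.

Let $\psi_0$ be the finite sum of the remaining $\psi_I$. The disc
$p^{\nu}\OO_C$ contains $0$ and $s^*$. Since $\ell+1-2n=j-n$, condition (b)
says that it contains no $s_{\ell}$ with $|\ell+1-2n|\le2E$. Corollary
\ref{psi}, now with $\Lambda=e\nu$, shows that $\psi_0$ is analytic on this
disc, of valuation $\ge-O(\nu^2)$. As $v(s^*)\ge eM$, we obtain
\[
v(\psi(0)-\psi(s^*))\ge\min\{E/4,\ e(M-\nu)-O(\nu^2)\}.
\]
The right side is at least a positive multiple of $\log R$, whereas
$v(\psi(s^*))\le O(\nu)$ by Lemma \ref{atstar}. Hence
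$v(\psi(0))=v(\psi(s^*))$, that is,
\[
v(c_N(0))=v(c_N(s^*))+v(g_N(0))-v(g_N(s^*)).
\]

Finally,
\[
v(g_N(s))=e\sum_{i\ge1}\ \sum_{s_{\ell}\equiv s\bmod p^i}m_N(\ell).
\]
The inner sums for $s=0$ and $s=s^*$ agree when $i\le M$, and both vanish once
$p^i$ exceeds a constant times $R$. For the other $i$ they differ by $O(R)$,
because they are sums, over two residue classes, of a unimodal function bounded
by $O(R)$. We conclude by the first inequality of Lemma \ref{atstar}.
\end{proof}

\subsection{End of the proof of Theorem \ref{Local}}

Let $k$ be large, $R=k$, and $M$ minimal with $p^M\ge\sqrt k$. Let
$h\le k/(q+1)$. If $h=O(\sqrt k)$, then (\ref{goal}) is trivial. Otherwise
Lemma \ref{good} supplies a good $n$ with $h-O(\sqrt k)\le n\le h-\sqrt k$. The
corresponding $N$ is less than $t(k+1)$, so $m_N(k)=0$ and $g_N(0)\neq0$. By
Lemma \ref{classical}(ii), (\ref{Sigma}) and Proposition \ref{key},
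\[
\Sigma_T(h)=\Sigma_{U(0)}(h)\ge Nh-v(c_N(0))
\ge\frac{\rho h^2}2-\frac{\rho(h-n)^2}2-O(k\log k).
\]
This is (\ref{goal}). Theorems \ref{Local} and \ref{Main} are proved.

\section{Forms of a fixed weight}

Keep $\Gamma$ torsion-free and $q\ge4$. Fix $k\in\Z$, on which the constants
may now depend, and let $U=U(0)$. Let $\mathrm{pr}_h$ be the projector onto the
sum of the generalized eigenspaces of slope $\le h$, along its closed
$U$-stable complement \cite{Se}.

\begin{thm}\label{Fixed}
(i) The number of slopes $\le h$ of $U$ is $\rho h+O(\sqrt{h\log h})$ as
$h\to\infty$.

(ii) There are an integer $m$ and a sequence of values $h\to\infty$ along which
$\mathrm{pr}_hU^m$ tends to $U^m$ in operator norm.
\end{thm}

\begin{proof}
For large $N$ we have $g_N(0)\neq0$. Taking $R=h$ in the previous argument
gives $\Sigma_U(h)\ge\rho h^2/2-O(h\log h)$, and (\ref{crude}) gives
$\Sigma_U(h)\le\rho h^2/2+O(h)$. Part (i) follows by taking differences, as
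before.

For (ii) let $M\to\infty$ and $R=2(q-1)Qp^M$. Choose a good $n\in[R/2,R]$, and
a rational $h\in(n,n+1)$ which is not a slope. On the circle $v(X)=-h$,
Proposition \ref{key} gives
\[
v(\det(1-XU))=-\Sigma_U(h)\le-\rho h^2/2+O(h).
\]
In the entire series $\det(1-XU)(1-XU)^{-1}$, each entry of the coefficient of
$X^j$ is a convergent signed sum of $j\times j$ minors of $U$. By the bound on
the rows of $U$, it has valuation $\ge j^2/(2\rho)-O(j)$. On our circle the
series thus has valuation $\ge-\rho h^2/2-O(h)$, and so
\[
\|(1-XU)^{-1}\|\le|X|^A
\]
with $A$ independent of $M$. For $m\ge0$, the coefficient of $X^m$ in the
Laurent expansion of $(1-XU)^{-1}$ on the circle is $(1-\mathrm{pr}_h)U^m$. By
Cauchy's inequality its norm is at most $|\pi|^{h(m-A)}$, which tends to $0$ if
$m>A$.
\end{proof}

\end{document}
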